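# Flexible stability in the operator norm for amenable groups and surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lubotzky and Salomon proved that $\mathbb Z^2$ is flexibly stable in the operator norm. We prove that a countable amenable group has this property if and only if it is Hilbert–Schmidt stable. In particular every $\mathbb Z^d$ has it, which answers their question about $\mathbb Z^3$. We also prove that every closed surface group has it, with an optimal bound on the number of added dimensions. The main step answers a question of Willett: in genus at least two, the winding number is the only obstruction to correction in the original dimension.

## 1. Introduction

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_1$ for the unnormalized trace norm, and $\|\cdot\|_2$ for the normalized Hilbert–Schmidt norm. The norm of a tuple is the largest norm of its entries. The usual and normalized traces are $\operatorname{Tr}$ and $\operatorname{tr}$.

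An *asymptotic representation* of a countable group $\Gamma$ is a sequence $\varphi_n:\Gamma\to U(d_n)$ with $\|\varphi_n(gh)-\varphi_n(g)\varphi_n(h)\|\to0$ for all $g,h$. A *correction* consists of representations $\pi_n:\Gamma\to U(k_n)$ and isometries $W_n:\mathbb C^{d_n}\to\mathbb C^{k_n}$ with
$$\|W_n^*\pi_n(g)W_n-\varphi_n(g)\|\to0\qquad(g\in\Gamma).$$
The group is *stable*, *flexibly stable* or *very flexibly stable* if corrections always exist with $k_n=d_n$, with $k_n/d_n\to1$, or with arbitrary $k_n$, respectively. *Hilbert–Schmidt stability* is stability with $\|\cdot\|_2$ used throughout.

Following [LS], let $D(\Gamma)$ be the infimum of the numbers $c$ such that corrections always exist with $\limsup k_n/d_n\le c$. A finite infimum is attained, by a diagonal argument, so flexible stability means $D(\Gamma)=1$. For a separable unital C\*-algebra $A$, define $D(A)$ in the same way using unital $*$-homomorphisms $A\to\prod M_{d_n}/\bigoplus M_{d_n}$. Then $D(\Gamma)=D(C^*(\Gamma))$.

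### Previous results

- Orientable surface groups of positive genus are not stable, because of a winding number obstruction (Voiculescu [Vo], Kazhdan [Ka]).
- For $\mathbb Z^2$ this is the only obstruction (Gong–Lin [GL], Eilers–Loring–Pedersen [ELP2]; see [DHK] for a quantitative version). The analogous statement for $\mathbb Z^3$ is false [GL]. The Klein bottle group is stable [ELP1].
- Lubotzky and Salomon [LS] deduced that $D(\mathbb Z^2)=1$. They showed that Eckhardt's groups $\widetilde G_p$ [Ec] are very flexibly stable but not flexibly stable. They asked for $D(\mathbb Z^3)$, and more generally for estimates of $D(\Gamma)$ for amenable $\Gamma$.
- Residually finite amenable groups and surface groups are very flexibly stable (Fournier-Facio–Willett [FW]). For the related problem of comparing two stably equivalent almost representations of an amenable group, Zhang [Zh] bounds the auxiliary dimension linearly.
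- Willett [Wi] corrected almost representations of closed surface groups, assuming zero winding number in the orientable case, after adding a representation of uncontrolled dimension. He asked whether that summand can be omitted for hyperbolic surfaces.

Flexible stability of surface groups in permutations is due to Lazarovich–Levit–Minsky [LLM].

### New results

Let $T(A)$ be the set of tracial states on $A$. Let $T_{\rm fd}(A)$ be the weak\* closure of the normalized traces of finite-dimensional representations. For $\tau\in T(A)$ put
$$c(\tau)=\inf\{c\ge1:\ \tau\le c\sigma\text{ for some }\sigma\in T_{\rm fd}(A)\}\in[1,\infty].$$

**Theorem A.** *For every countable amenable group $\Gamma$,*
$$D(\Gamma)=\sup_{\tau\in T(C^*(\Gamma))}c(\tau).$$
*In particular, $\Gamma$ is flexibly stable in the operator norm if and only if it is Hilbert–Schmidt stable.*

Since finitely supported probability measures are weak\* dense, all countable abelian groups are flexibly stable. By the Hilbert–Schmidt results of [ES, LV], so are finitely generated virtually nilpotent groups and the lamplighter group. On the other hand, we show that $D(\widetilde G_p)=\infty$.

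For $u\in U(n)^q$, let $\Phi(u)$ be one of the surface words
$$\prod_{i=1}^g u_{2i-1}u_{2i}u_{2i-1}^{-1}u_{2i}^{-1}\quad(\text{orientable},\ q=2g),\qquad u_1^2\cdots u_q^2\quad(\text{non-orientable}).$$
Put $\delta(u)=\|\Phi(u)-1\|$. In the orientable case, when $\delta(u)<2$, the winding number is
$$w(u)=\tfrac1{2\pi i}\operatorname{Tr}\log\Phi(u)\in\mathbb Z .$$
It is locally constant, additive under direct sums, and satisfies $|w(u)|\le n\delta(u)/4$.

**Theorem B.** *Let $q\ge3$ and $u\in U(n)^q$. In the orientable case assume $\delta(u)<2$ and $w(u)=0$. Then there is $U\in U(n)^q$ with*
$$\Phi(U)=1,\qquad \|U-u\|\le C\sqrt{\delta(u)},$$
*where $C$ depends only on $q$. In particular, non-orientable hyperbolic surface groups are stable.*

Let $e(u,\varepsilon)$ be the least value of $k-n$ for which there are $U\in U(k)^q$ and an isometry $W:\mathbb C^n\to\mathbb C^k$ with
$$\Phi(U)=1,\qquad \|U_iW-Wu_i\|\le\varepsilon\quad(1\le i\le q).$$
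This condition implies $\|W^*U_iW-u_i\|\le\varepsilon$, and it passes to words of length $l$ with error $l\varepsilon$.

**Theorem C.** *In the orientable case of genus $g\ge1$, there are $C,\varepsilon_0>0$, depending only on $g$, such that whenever $C\sqrt{\delta(u)}\le\varepsilon\le\varepsilon_0$ and $\varepsilon>0$:*

1. $e(u,\varepsilon)\le C\,n\,\delta(u)/\varepsilon^2$;
2. $e(u,\varepsilon)\ge C^{-1}|w(u)|/\varepsilon^2$;
3. *if $g\ge2$, then* $e(u,\varepsilon)\le C|w(u)|/\varepsilon^2$.

Taking $\varepsilon=\delta^{1/3}$ gives error $\delta^{1/3}$ in dimension at most $(1+C\delta^{1/3})n$. The remaining closed surfaces have virtually abelian groups and are covered by Theorem A. Hence **every closed surface group is flexibly stable in the operator norm**.

Bound (1) is optimal up to the constant. This follows from (2), because multiples of Voiculescu's clock and shift pair, with the other generators equal to $1$, have $|w|\ge n\delta/2\pi$. Thus the case $g=1$ is a sharp quantitative form of the main theorem of [LS]. For $g\ge2$, the theorem determines the order of $e(u,\varepsilon)$ for each individual $u$.

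### Sources of ideas

The upper bound in Theorem A uses an Arveson-style quasicentral cutoff, guided by Schafhauser's trace-kernel viewpoint [Sc]. The lower bound extends an argument of [Ec, LS].

Theorem B uses the symplectic form of Atiyah–Bott and Goldman [Go], in the group-valued setting of [AMM], and an approximate version of the vanishing of signatures of flat unitary bundles on surfaces. We prove the facts we need directly. Cancelling an error by a quadratic term recalls Nash's iteration, and walking randomly in an approximate kernel recalls discrepancy theory [LM].

## 2. Amenable groups

In this section $A$ is separable, unital and nuclear, and all representations are unital. "Ucp" means unital completely positive. "RFD" means that finite-dimensional representations separate points. We use basic facts on ucp maps, including the Choi–Effros lifting theorem [BO], and three published results.

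**(F1)** Let $\mathcal M$ be a tracial ultraproduct of matrix algebras whose sizes tend to infinity. Every $\tau\in T(A)$ is induced by a unital $*$-homomorphism $A\to\mathcal M$, unique up to unitary conjugacy. This is the standard consequence of Connes' theorem [Co] that $\pi_\tau(A)''$ is hyperfinite.

**(F2)** If $A$ satisfies the UCT, every faithful $\tau\in T(A)$ is *quasidiagonal* [TWW]. That is, $\tau=\lim\operatorname{tr}\circ\varphi_n$ for ucp maps $\varphi_n:A\to M_{d_n}$ that are asymptotically multiplicative in operator norm. For countable amenable $\Gamma$, the algebra $C^*(\Gamma)$ satisfies the UCT [Tu].

**(F3)** A countable amenable group is Hilbert–Schmidt stable if and only if $T_{\rm fd}(C^*(\Gamma))=T(C^*(\Gamma))$ [HS, Theorem 4].

**Lemma 2.1.** *Suppose $A$ is RFD. For each finite $F\subset A$ and $\varepsilon>0$ there is $b$ with the following property. For every $r$ and every ucp map $\theta:A\to M_r$, there are a representation $\rho'$ of dimension at most $br$ and an isometry $V'$ such that $\|V'^*\rho'(a)V'-\theta(a)\|<\varepsilon$ for $a\in F$.*

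*Proof.* Nuclearity gives ucp maps $\alpha:A\to M_k$ and $\beta_0:M_k\to A$ with $\|\beta_0\alpha(a)-a\|<\varepsilon$ on $F$.

Completely positive maps $A\to M_k$ correspond to positive functionals on $M_k(A)$. By RFD and Hahn–Banach, each such functional is a weak\* limit of vector functionals of finite-dimensional representations. So $\alpha$ is a pointwise limit of maps $V^*\rho(\cdot)V$ with $\rho$ finite-dimensional. Since $V^*V\to1$, we may take the $V$ to be isometries.

We obtain a representation $\rho:A\to M_m$ and a ucp map $\beta=\beta_0(V^*\cdot V):M_m\to A$ with $\|\beta\rho(a)-a\|<\varepsilon$ on $F$. The ucp map $\theta\beta:M_m\to M_r$ has a Stinespring dilation $z\mapsto V'^*(z\otimes1_{mr})V'$. Take $\rho'=\rho\otimes1_{mr}$ and $b=m^2$. ∎

The next lemma converts a Hilbert–Schmidt error into a small number of extra dimensions.

**Lemma 2.2.** *Suppose $A$ is RFD. Let $F$ be a finite set of self-adjoint contractions, and let $\varepsilon>0$. There is $b'$ with the following property. Let $\varphi:A\to M_d$ be ucp, let $\rho:A\to M_m$ be a representation, and let $V:\mathbb C^d\to\mathbb C^m$ be an isometry. Put $\Delta_a=V^*\rho(a)V-\varphi(a)$. Then there are a representation $\pi$ and an isometry $W$ with*
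$$\dim\pi\le m+b'd\sum_{a\in F}\|\Delta_a\|_2^2,\qquad \|W^*\pi(a)W-\varphi(a)\|\le3\varepsilon\quad(a\in F).$$

*Proof.* Let $K_0$ be the span of the eigenvectors of the $\Delta_a$, $a\in F$, with eigenvalues of modulus greater than $\varepsilon$. Then
$$\dim K_0\le d\varepsilon^{-2}\sum_{a\in F}\|\Delta_a\|_2^2,\qquad \|\Delta_a|_{K_0^\perp}\|\le\varepsilon .$$
Fix an integer $l\ge\max(2,\pi/\varepsilon)$. Put $K_{j+1}=K_j+\sum_{a\in F}\varphi(a)K_j$ and $K=K_{l-1}$, so that $\dim K\le(1+|F|)^l\dim K_0$. Each $\varphi(a)$, $a\in F$, is self-adjoint, and hence block tridiagonal for the decomposition
$$K_0\oplus(K_1\ominus K_0)\oplus\dots\oplus(K_{l-1}\ominus K_{l-2})\oplus K^\perp .$$
Let $\Theta$ act on these summands by $j\pi/2l$, for $j=0,\dots,l$. Then $\|[\Theta,\varphi(a)]\|\le\pi/l\le\varepsilon$. With $s=\sin\Theta$ and $c=\cos\Theta$, the operator
$$s\varphi(a)s+c\varphi(a)c=\tfrac12\big(e^{i\Theta}\varphi(a)e^{-i\Theta}+e^{-i\Theta}\varphi(a)e^{i\Theta}\big)$$
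is therefore within $\varepsilon$ of $\varphi(a)$.

The range of $s$ lies in $K_0^\perp$, and the range of $c$ lies in $K$. Apply Lemma 2.1 to the compression of $\varphi$ to $K$, obtaining $\rho'$ and $V'$ (both zero if $K=0$). Put
$$\pi=\rho\oplus\rho',\qquad W\xi=(Vs\xi,V'c\xi).$$
Then $W$ is an isometry, and $W^*\pi(a)W$ is within $2\varepsilon$ of $s\varphi(a)s+c\varphi(a)c$. ∎

**Proposition 2.3.** *If $A$ is separable, unital, nuclear and RFD, then $D(A)\le\sup_{\tau\in T(A)} c(\tau)$.*

*Proof.* Assume the supremum $c$ is finite. Lift a given homomorphism $A\to\prod M_{d_n}/\bigoplus M_{d_n}$ to ucp maps $\varphi_n:A\to M_{d_n}$. Fix $F,\varepsilon$ as in Lemma 2.2, and fix $c<c'<c''$. By a diagonal argument, it suffices to show that for all large $n$, the map $\varphi_n$ is within $3\varepsilon$ on $F$ of a compression of a representation of dimension at most $c''d_n$.

Suppose this fails along a subsequence. Then $d_n\to\infty$ along it, since otherwise a further subsequence would converge to a representation. We may also assume that $\operatorname{tr}\circ\varphi_n$ converges to some $\tau\in T(A)$. Write
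$$c'\sigma=\tau+(c'-1)\tau',\qquad \sigma\in T_{\rm fd}(A),\quad\tau'\in T(A).$$

There are representations $\rho_n$ of dimension $m_n$ with $\operatorname{tr}\circ\rho_n\to\sigma$ and $m_n/d_n\to c'$. To get them, take representations whose traces tend to $\sigma$, repeat terms so that the $n$th has dimension $o(d_n)$, and take suitable multiples.

Fix a free ultrafilter $\omega$. By (F1) there is a homomorphism $\psi$ with trace $\tau'$ into the tracial ultraproduct of the $M_{m_n-d_n}$. The homomorphisms $(\varphi_n)\oplus\psi$ and $(\rho_n)$ into the tracial ultraproduct of the $M_{m_n}$ both have trace $\sigma$. By (F1) they are unitarily conjugate. Lift the conjugating unitary to a sequence of unitaries and restrict these to $\mathbb C^{d_n}$. This gives isometries $V_n$ with
$$\lim_\omega\|V_n^*\rho_n(a)V_n-\varphi_n(a)\|_2=0\qquad(a\in A).$$
Lemma 2.2 now gives the required approximation in dimension less than $c''d_n$ for $\omega$-almost all $n$, a contradiction. ∎

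In particular, $C(X)$ is flexibly stable for every compact metrizable space $X$.

**Proof of Theorem A.** Let $A=C^*(\Gamma)$. By amenability, $A$ is nuclear and its canonical trace $\tau_0$ is faithful. If $\sup c(\tau)<\infty$, then $\tau_0$ is dominated by a multiple of a trace in $T_{\rm fd}(A)$, so $A$ is RFD. Proposition 2.3 gives $D(\Gamma)\le\sup c(\tau)$.

Conversely, every $\tau\in T(A)$ is a limit of the faithful traces $(1-s)\tau+s\tau_0$. By (F2) and a diagonal argument, $\tau$ is quasidiagonal, witnessed by some $(\varphi_n)$. Suppose $(\pi_n,W_n)$ is a correction with $\limsup k_n/d_n\le c$. For $a\ge0$,
$$\operatorname{tr}(W_n^*\pi_n(a)W_n)\le\frac{k_n}{d_n}\operatorname{tr}\pi_n(a).$$
Passing to a subsequence gives $\tau\le c\sigma$ with $\sigma\in T_{\rm fd}(A)$. Hence $c(\tau)\le D(\Gamma)$.

Finally, $\tau\le c\sigma$ implies $\|\tau-\sigma\|\le2(c-1)$. So $c(\tau)=1$ exactly when $\tau\in T_{\rm fd}(A)$, and the last assertion follows from (F3). ∎

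**Example 2.4: $D(\widetilde G_p)=\infty$.** For a prime $p$, the solvable group $\widetilde G_p$ consists of the upper triangular $5\times5$ matrices over $\mathbb Z[1/p]$ with diagonal $(1,p^i,p^j,1,1)$ and integer $(4,5)$ entry. Put $a=1+e_{14}$, $s=1+e_{45}$ and $z=1+p^{-1}e_{15}$. Then $z$ is central, $sas^{-1}=az^{-p}$, and $\Lambda=\langle a,z^p\rangle$ is normal.

Let $\pi$ be a finite-dimensional irreducible representation. The central subgroup $1+\mathbb Z[1/p]e_{15}$ consists of commutators, so taking determinants shows that its image is finite. This image is $p$-divisible, so, as in [Ec], the scalar $\pi(z)$ has order $r$ prime to $p$. The spectral distribution of $\pi(a)$ is therefore invariant under the $r$th roots of unity. It gives an arc $I$ mass at most $|I|+1/r$, where $|I|$ is normalized length.

Given $r_0$, choose an open neighborhood $O$ of $\zeta=e^{2\pi i/p}$ containing no root of unity whose order is at most $r_0$ and prime to $p$. For every $\sigma\in T_{\rm fd}$ and every open arc $I$, the joint distribution of $(a,z)$ gives $I\times O$ mass at most $|I|+1/r_0$. It therefore has no atom at $(1,\zeta)$. For the trace $1_\Lambda$, this point has mass $1/p$. Thus $c(1_\Lambda)=\infty$, and no linear enlargement of the dimension suffices.

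## 3. Surface words: an infinitesimal correction

In Sections 3 and 4 we assume $q\ge3$. The letter $C$ and the implicit constants in $O(\cdot)$ depend only on $q$.

Let $\mathfrak u$ be the real space of skew-Hermitian $n\times n$ matrices, with inner product $\langle x,y\rangle=\operatorname{Tr}(x^*y)$. Adjoints, norms and traces of *linear maps on sums of copies of $\mathfrak u$* refer to this Euclidean structure. Let $\mathfrak g$ be the traceless part of $\mathfrak u$ in the orientable case, and let $\mathfrak g=\mathfrak u$ otherwise.

Write $\Phi(u)=\ell_1\cdots\ell_N$, where $N=2q$ and each $\ell_j$ is a letter $u_i^{\pm1}$. Put $p_0=1$ and $p_j=\ell_1\cdots\ell_j$. For $\xi\in\mathfrak u^q$ let $e^\xi u=(e^{\xi_i}u_i)_i$, and define
$$y_j=\begin{cases}\operatorname{Ad}(p_{j-1})\xi_i&\text{if the $j$th letter is }u_i,\\ -\operatorname{Ad}(p_j)\xi_i&\text{if the $j$th letter is }u_i^{-1}.\end{cases}$$
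Then $\Phi(e^\xi u)=e^{y_1}\cdots e^{y_N}\Phi(u)$. Hence
$$\Phi(e^\xi u)=\Big(1+L\xi+Q(\xi)+\tfrac12(L\xi)^2+O(\|\xi\|^3)\Big)\Phi(u),\tag{1}$$
where
$$L\xi=\sum_jy_j,\qquad Q(\xi)=\tfrac12\sum_{j<k}[y_j,y_k].$$
Both maps take values in $\mathfrak g$. For a positive semidefinite operator $\Sigma$ on $\mathfrak u^q$, let $Q[\Sigma]=\mathbb E\,Q(\xi)$, where $\xi$ is any centered random vector with covariance $\Sigma$. This is linear in $\Sigma$.

**Proposition 3.1.** *There are $\delta_1,C_1>0$, depending only on $q$, with the following property. Let $\delta(u)\le\delta_1$, let $0<t\le1$, and let $m\in\mathfrak g$ with $\|m\|\le1$. Then there are $\eta\in\mathfrak u^q$ and $\Sigma\ge0$ such that*
$$\|\eta\|\le C_1/t,\qquad \Sigma\le C_1/n,\qquad L\Sigma L^*\le C_1t^2/n,\tag{2}$$
*and $L\eta+Q[\Sigma]=m$.*

The proof is an approximate dimension count. For $x$ nearly orthogonal to the range of $L$, the form $\langle x,Q(\cdot)\rangle$ has $q/2$ units of positive directions. Requiring $L\xi\approx0$ costs one unit, and $q/2>1$.

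### Step 1. Duality

The values $L\eta+Q[\Sigma]$ allowed by (2) form a compact convex subset of $\mathfrak g$. By separation, it suffices to show that for each $x\in\mathfrak g$, one of these values has inner product at least $\|x\|_1$ with $x$.

Fix $x$ and put
$$\beta=\max_{\|\eta\|\le1}\langle x,L\eta\rangle .$$
We will construct $\Sigma\ge0$ with
$$\Sigma\le C/n,\qquad L\Sigma L^*\le Ct^2/n,\qquad\langle x,Q[\Sigma]\rangle\ge\|x\|_1-C\beta/t.\tag{3}$$
The proposition then follows with $C_1=C$, because a suitable $\eta$ contributes $C_1\beta/t$.

Let $j'$ be the other position in the word at which the generator in position $j$ occurs. Put $\nu=1$ in the orientable case and $\nu=-1$ otherwise. Define
$$R_j=\begin{cases}\operatorname{Ad}(p_{j'}p_{j-1}^{-1})=\operatorname{Ad}(p_{j'-1}p_j^{-1}),&\nu=1,\\ -\operatorname{Ad}(p_{j'-1}p_{j-1}^{-1})=-\operatorname{Ad}(p_{j'}p_j^{-1}),&\nu=-1.\end{cases}\tag{4}$$
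Then $R_{j'}=R_j^{-1}$. The vectors $y$ arising from some $\xi$ are exactly those with $y_{j'}=-R_jy_j$ for all $j$. Consequently
$$\beta=\sum_{j:\,j<j'}\|x-R_jx\|_1 .$$
We have $|\operatorname{Tr}x|\le\beta$: the trace is zero when $\nu=1$, and $\operatorname{Tr}(x-R_jx)=2\operatorname{Tr}x$ when $\nu=-1$.

Put $\kappa=n\beta$, and let $T_0=\operatorname{ad}x$, a skew-symmetric operator on $\mathfrak u$. If $z\in\mathfrak u$ has eigenvalues $z_a$, then $\|\operatorname{ad}z\|_1=\sum_{a,b}|z_a-z_b|$. This lies between $n\|z\|_1-n|\operatorname{Tr}z|$ and $2n\|z\|_1$. Since $R_jT_0R_j^{-1}=\nu\operatorname{ad}(R_jx)$, we obtain
$$\|T_0\|_1\ge n\|x\|_1-\kappa,\qquad \|R_jT_0-\nu T_0R_j\|_1\le2\kappa .\tag{5}$$

### Step 2. The orientation double cover

Let $\mathcal H=\mathfrak u^N\oplus\mathfrak u^N$, with blocks indexed by $(j,s)$ for $1\le j\le N$ and $s=\pm1$. Define four operators on $\mathcal H$.

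- $R$ maps block $(j,s)$ to block $(j',\nu s)$ by $R_j$.
- $X$ maps block $(j,s)$ to block $(j+s,s)$, with the first index taken modulo $N$. It acts by the identity, except on the two *marked* blocks $(N,+)$ and $(1,-)$, where it acts by $-1$.
- $T$ acts on block $(j,s)$ by $sT_0$.
- $\gamma$ exchanges blocks $(j,+)$ and $(j,-)$.

The operators $R$ and $\gamma$ are commuting orthogonal involutions, and $X$ is orthogonal with $X^N=-1$. Put
$$E=\tfrac12(1-R),\qquad\mathcal V=E\mathcal H,\qquad\Pi=\tfrac12(1+\gamma),$$
$$S=(1+X)(1-X)^{-1}=X+\dots+X^{N-1}.$$
Explicitly, $(Sy)_{k,s}=s\big(\sum_{j<k}y_{j,s}-\sum_{j>k}y_{j,s}\big)$. Thus $S$ and $T$ are commuting skew-symmetric operators, and both anticommute with $\gamma$.

The map $\theta\xi=\frac12(y,y)$ is an isometry from $\mathfrak u^q$ onto $\Pi\mathcal V$. Let $\widehat L:\mathcal H\to\mathfrak u\oplus\mathfrak u$ sum over $j$, separately for each $s$. Since $\langle x,[y_j,y_k]\rangle=\langle T_0y_j,y_k\rangle$, we have
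$$\langle x,Q(\xi)\rangle=\tfrac12\langle ST\theta\xi,\theta\xi\rangle,\qquad\widehat L\theta\xi=\tfrac12(L\xi,L\xi).\tag{6}$$

The operator $Z=RX$ permutes the blocks by $(j,s)\mapsto((j+s)',\nu s)$. In the orientable case its orbits are
$$4i\to4i+3\to4i+2\to4i+1\to4i+4\qquad(s=+),$$
$$4i+5\to4i+2\to4i+3\to4i+4\to4i+1\qquad(s=-).$$
In the non-orientable case they are
$$(2i,+)\to(2i+2,-)\to(2i+2,+),\qquad(2i+1,+)\to(2i+1,-)\to(2i-1,+).$$
In both cases there are two cycles of length $N$, each containing one marked block.

Change coordinates by $\operatorname{Ad}(p_j^{-1})$ on block $(j,+)$ and by $\operatorname{Ad}(p_{j-1}^{-1})$ on block $(j,-)$. By (4), every nonzero block of $Z$ becomes $\nu$, except that those leaving the marked blocks become $-\nu\operatorname{Ad}(\Phi(u))^{\pm1}$. Since $N$ is even,
$$Z^N\text{ is block diagonal},\qquad\|Z^N+1\|\le2\delta_1.\tag{7}$$
For $0<j<N$, the diagonal blocks of $Z^j$ vanish. We assume $\delta_1\le1/2$ from now on.

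For $0\le r\le1$ put $S_r=(1+rX)(1-rX)^{-1}$. Direct calculation gives the factorization
$$G_r:=ES_r+(1-E)=(1-rZ)(1-rX)^{-1}.\tag{8}$$
We have
$$(1-rZ)^{-1}=\sum_{j=0}^{N-1}r^jZ^j(1-r^NZ^N)^{-1},\tag{9}$$
and likewise for $X$. By (7), both inverses have norm at most $N$. Hence $\|G_r^{\pm1}\|\le C$.

The operator $G_r$ preserves $\mathcal V$. Its restriction $\Omega_r=ES_r|_{\mathcal V}$ therefore satisfies $\|\Omega_r^{\pm1}\|\le C$. In particular, $\Omega=\Omega_1$ is skew-symmetric and invertible. Write
$$\Omega=J|\Omega|,\qquad B=|\Omega|^{-1/2}.$$
Then $J$ is orthogonal, $J^2=-1$, and $B\Omega B=J$. On $\mathcal V$, the involution $\gamma$ commutes with $B$ and anticommutes with $J$.

### Step 3. Approximate commutation

Write $Y\approx Y'$ if $\|Y-Y'\|_1\le C\kappa$. Call an operator $Y$ on $\mathcal H$ *tame* if $\|Y\|\le C$ and $YT\approx TY$. Use the same term on $\mathcal V$, with $T_{\mathcal V}=ET|_{\mathcal V}$ in place of $T$.

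The operator $X$ commutes with $T$, and $R$ and $E$ are tame by (5). Tameness is preserved by sums, products, adjoints and compression to $\mathcal V$. It is preserved by inverses of norm at most $C$, because $[Y^{-1},T]=-Y^{-1}[Y,T]Y^{-1}$. Thus $G_r^{\pm1}$ and $\Omega_r^{\pm1}$ are tame, uniformly in $r$. The spectrum of $\Omega^*\Omega$ lies in $[1/C,C]$, so the Cauchy integral formula shows that $B$ and $J$ are tame.

Put
$$T'=\tfrac12(T_{\mathcal V}-JT_{\mathcal V}J),\qquad H=JT'.$$
The operator $T'$ is skew-symmetric, commutes with $J$, anticommutes with $\gamma$, and satisfies $T'\approx T_{\mathcal V}$. Hence $H$ is symmetric and commutes with $J$, $T'$ and $\gamma$. Moreover,
$$B\,(EST|_{\mathcal V})\,B\approx B\Omega T_{\mathcal V}B\approx JT_{\mathcal V}\approx H.\tag{10}$$

The space $\mathcal V$ is the orthogonal sum of $N$ graphs, one for each pair of blocks exchanged by $R$. On each graph, $T_{\mathcal V}$ is orthogonally equivalent to $\pm\frac12(T_0+\nu R_j^{-1}T_0R_j)$, which is $\approx\pm T_0$ by (5). Therefore
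$$\|H\|_1=\|T'\|_1\ge N\|T_0\|_1-C\kappa.\tag{11}$$

### Step 4. The signature is small

We claim that
$$|\operatorname{Tr}H|\le C\delta_1\|T_0\|_1+C\kappa.\tag{12}$$

Since $\langle(1+rX)v,(1-rX)v\rangle=(1-r^2)\langle v,v\rangle\ge0$, the symmetric part of $\Omega_r$ is positive semidefinite. For $0\le s\le1$ put $Y_{r,s}=1-s+s\Omega_r$. In the Euclidean norm,
$$|Y_{r,s}v|^2\ge(1-s)^2|v|^2+s^2|\Omega_rv|^2\ge|v|^2/C.$$
So $Y_{r,s}^{-1}$ is tame, uniformly in $r$ and $s$.

The principal logarithm is $\log\Omega_r=\int_0^1(\Omega_r-1)Y_{r,s}^{-1}\,ds$. With a dot denoting $d/dr$, we have
$$\frac d{dr}\log\Omega_r=\int_0^1Y_{r,s}^{-1}\dot\Omega_rY_{r,s}^{-1}\,ds,\qquad\int_0^1Y_{r,s}^{-2}\,ds=\Omega_r^{-1},\qquad\|\dot\Omega_r\|\le C.$$
Tameness and cyclicity of the trace give
$$\frac d{dr}\operatorname{Tr}(T_{\mathcal V}\log\Omega_r)=\operatorname{Tr}(T_{\mathcal V}\dot\Omega_r\Omega_r^{-1})+O(\kappa)=\operatorname{Tr}(T\dot G_rG_r^{-1})+O(\kappa).$$
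For the second equality, note that $\dot G_rG_r^{-1}$ has range in $\mathcal V$ and restricts there to $\dot\Omega_r\Omega_r^{-1}$, and that $(1-E)TE\approx0$.

By (8),
$$\dot G_rG_r^{-1}=-Z(1-rZ)^{-1}+G_r\,X(1-rX)^{-1}G_r^{-1}.$$
In the trace against $T$, the conjugation by $G_r$ can be removed at a cost of $O(\kappa)$. Since $T$ is block diagonal, only diagonal blocks then contribute. By (9), the block diagonal part of $Z(1-rZ)^{-1}$ is $r^{N-1}Z^N(1-r^NZ^N)^{-1}$, and likewise for $X$. By (7), these two parts differ by at most $C\delta_1$ in norm. Hence
$$\Big|\frac d{dr}\operatorname{Tr}(T_{\mathcal V}\log\Omega_r)\Big|\le C\delta_1\|T_0\|_1+C\kappa .$$

Now integrate from $0$ to $1$. We have $\Omega_0=1$ and $\log\Omega_1=\log|\Omega|+\frac\pi2J$. The trace of $T_{\mathcal V}\log|\Omega|$ vanishes, because one factor is real skew-symmetric and the other is symmetric. Since $\operatorname{Tr}(T_{\mathcal V}J)=\operatorname{Tr}H$, this proves (12).

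Let $P$ be the spectral projection of $H$ for $(0,\infty)$. Conjugation by $J$ fixes $H$ and exchanges $\Pi$ with $1-\Pi$. So
$$\operatorname{Tr}(H\Pi P)=\tfrac12\operatorname{Tr}(HP)=\tfrac14(\|H\|_1+\operatorname{Tr}H).$$
Fix $\delta_1$ so that $C\delta_1\le1$ in (12). Since $N\ge6$, estimates (11) and (12) give
$$\operatorname{Tr}(H\Pi P)\ge\tfrac54\|T_0\|_1-C\kappa.\tag{13}$$

### Step 5. Passing to the approximate kernel

Define maps $\mathcal V\to\mathfrak u\oplus\mathfrak u$ by
$$M=\widehat LBP,\qquad A=M(t^2+M^*M)^{-1/2}.$$
Then $\|A\|\le1$. We also write $\gamma$ for the flip on $\mathfrak u\oplus\mathfrak u$, and $\Pi$ for its fixed-space projection. Both $M$ and $A$ intertwine the two operators $\gamma$.

With $\widehat T_0=T_0\oplus(-T_0)$, we have
$$\widehat T_0M=\widehat LTBP\approx\widehat LBT'P=MT'.$$
We claim that
$$\|\widehat T_0A-AT'\|_1\le C\kappa/t.\tag{14}$$
Let $f(s)=s/\sqrt{1+s^2}$. Its derivative has integrable Fourier transform, since $f',f''\in L^2(\mathbb R)$. For self-adjoint $F$ we have $\|[e^{isF},Y]\|_1\le|s|\,\|[F,Y]\|_1$, after complexifying. Thus $\|[f(F),Y]\|_1\le C\|[F,Y]\|_1$. Apply this with
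$$F=\frac1t\begin{pmatrix}0&M^*\\M&0\end{pmatrix},\qquad Y=T'\oplus\widehat T_0 .$$
Here $\|[F,Y]\|_1\le C\kappa/t$, and the lower left entry of $f(F)$ is $A$. This proves (14).

Now put
$$\Sigma_0=P-A^*A=t^2P(t^2+M^*M)^{-1},\qquad\Sigma_1=B\,\Pi\Sigma_0\,B .$$
We have $0\le\Sigma_0\le P$, and $\Pi$ commutes with $\Sigma_0$ and $B$. So $\Sigma_1$ is positive semidefinite and supported on $\Pi\mathcal V$. Extend it by zero to $\mathcal H$. Then
$$\Sigma_1\le C,\qquad\widehat L\Sigma_1\widehat L^*\le M\Sigma_0M^*\le t^2.\tag{15}$$

Since $\|\Pi\widehat T_0\|_1=\|T_0\|_1$, estimate (14) gives
$$|\operatorname{Tr}(H\Pi A^*A)|=|\operatorname{Tr}(A^*\Pi AT'J)|\le\|\Pi AT'\|_1\le\|T_0\|_1+C\kappa/t .$$
Together with (10) and (13), this yields
$$\operatorname{Tr}(ST\Sigma_1)\ge\tfrac14\|T_0\|_1-C\kappa/t .$$

Finally, let $\Sigma=\frac8n\theta^*\Sigma_1\theta$. The first two bounds in (3) follow from (6) and (15). By (5) and (6),
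$$\langle x,Q[\Sigma]\rangle=\frac4n\operatorname{Tr}(ST\Sigma_1)\ge\|x\|_1-C\beta/t .$$
This proves (3), and with it Proposition 3.1. ∎

## 4. A random walk, and the proof of Theorem B

The factors $1/n$ in (2) give operator norm estimates that do not depend on the dimension.

**Lemma 4.1.** *Let $\zeta_0,\dots,\zeta_{K-1}$ be random elements of $\mathfrak u$. Suppose that, conditionally on the past, $\zeta_k$ is a linear function of independent uniform signs, with covariance at most $a/n$. Let $v_k$ be unitaries determined by the past. Then $\|\mathbb E(\zeta_k^2\mid\text{past})\|\le a$, and for $s>0$,*
$$\mathbb P\Big(\max_{k\le K}\Big\|\sum_{j<k}\zeta_jv_j\Big\|>2s\sqrt{Ka}\Big)\le9^{4n}e^{-s^2n/2}.$$

*Proof.* Every orthonormal basis $(e_\alpha)$ of $\mathfrak u$ satisfies $\sum e_\alpha^*e_\alpha=n\cdot1$. Diagonalizing the covariance gives the first claim.

For unit vectors $b,b'\in\mathbb C^n$, the functional $\zeta\mapsto\operatorname{Re}\langle\zeta v_jb,b'\rangle$ on $\mathfrak u$ has norm at most one. Since $\cosh x\le e^{x^2/2}$,
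$$\mathbb E\big(e^{\lambda\operatorname{Re}\langle\zeta_jv_jb,b'\rangle}\mid\text{past}\big)\le e^{\lambda^2a/2n}.$$
By the maximal inequality for the exponential supermartingale, the probability that some partial sum of these scalars exceeds $s\sqrt{Ka}$ is at most $e^{-s^2n/2}$.

The unit sphere of $\mathbb C^n$ has a $\frac14$-net with at most $9^{2n}$ points. For every matrix $Y$, we have $\|Y\|\le2\max\operatorname{Re}\langle Yb,b'\rangle$, with $b,b'$ ranging over the net. A union bound finishes the proof. ∎

**Proposition 4.2.** *There are $\delta_0,C_2>0$, depending only on $q$, with the following property. If $\delta=\delta(u)\le\delta_0$ and $\log\Phi(u)\in\mathfrak g$, then there is $u'\in U(n)^q$ with*
$$\|u'-u\|\le C_2\sqrt\delta,\qquad\delta(u')\le\delta/2,\qquad\log\Phi(u')\in\mathfrak g .$$

*Proof.* Assume $\delta>0$ and $4\delta_0\le\delta_1$. Let $\mu=\log\Phi(u)$, so that $\|\mu\|\le2\delta$. Put
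$$m=-\frac\mu{2\delta},\qquad t=c\sqrt\delta,\qquad h=\frac{2\delta}K .$$
The constant $c\in(0,1]$ will depend only on $q$. The integer $K$ will be taken large after everything else is fixed. We write $O_*$ for bounds that may depend on $q,n,\delta,t$, but not on $K$ or on the step.

Define a random walk starting at $u^0=u$. If $\delta(u^k)>4\delta$, the walk stops, and all later increments are zero. Otherwise apply Proposition 3.1 at $u^k$, with the fixed $m$ and $t$, to obtain $\eta_k$ and $\Sigma_k$. Let $\xi_k$ be $\Sigma_k^{1/2}$ applied to a fresh vector of independent signs in an orthonormal basis of $\mathfrak u^q$. Set
$$u^{k+1}=e^{\sqrt h\,\xi_k+h\eta_k}\,u^k .$$
The underlying probability space is finite.

Write $\Phi_k,L_k,Q_k$ for the data at $u^k$. Before stopping, Taylor expansion and (1) give
$$u_i^{k+1}-u_i^k=\sqrt h\,\xi_{k,i}u_i^k+h\big(\eta_{k,i}+\tfrac12\xi_{k,i}^2\big)u_i^k+O_*(h^{3/2}),$$
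$$\Phi_{k+1}-\Phi_k=\sqrt h\,(L_k\xi_k)\Phi_k+h\big(L_k\eta_k+Q_k(\xi_k)+\tfrac12(L_k\xi_k)^2\big)\Phi_k+O_*(h^{3/2}).$$

*Terms of order $\sqrt h$.* Apply Lemma 4.1 to each of the $q$ coordinates of $\xi_k$ with $a=C_1$, and to $L_k\xi_k$ with $a=C_1t^2$. Choose $s=s(q)$ so that the $q+1$ failure probabilities sum to at most $1/2$ for every $n$. With probability at least $1/2$, all partial sums of these terms have norm at most $C\sqrt\delta$ in the first expansion, and at most $Ct\sqrt\delta$ in the second.

*Terms of order $h$.* Replace these by their conditional expectations. The differences form martingales with $K$ increments of size $O_*(h)$. By Doob's $L^2$ inequality, their maxima tend to zero in probability as $K\to\infty$. By Proposition 3.1 and Lemma 4.1, the conditional expectation has norm at most $Ch/t$ in the first expansion. In the second it equals
$$h\big(m+O(t^2)\big)\Phi_k=hm+O(h\delta),$$
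because $\|\Phi_k-1\|\le4\delta$ and $t^2\le\delta$.

*Remainders.* Their total is $O_*(Kh^{3/2})$, which tends to zero.

For large $K$, there is therefore an outcome on which the bounds for the terms of order $\sqrt h$ hold, and the errors that tend to zero total at most $\delta^2$. Note that $khm=-(k/K)\mu$ and $\Phi_0=1+\mu+O(\delta^2)$. On this outcome, for all $k\le K$ up to and including any stopping time,
$$\|u^k-u\|\le C\sqrt\delta/c,\qquad\big\|\Phi_k-1-(1-k/K)\mu\big\|\le Cc\,\delta+C\delta^2 .$$
Here $C$ does not depend on $c$. Choose $c$ and $\delta_0$ so that the last bound is at most $\delta/2$. Then $\delta(u^k)\le5\delta/2$, so the walk never stops. The endpoint $u'=u^K$ satisfies the two required inequalities.

In the orientable case, $\operatorname{Tr}\log\Phi_k$ lies in $2\pi i\mathbb Z$ and changes by $O_*(\sqrt h)$ at each step. For large $K$ it therefore stays zero. ∎

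**Proof of Theorem B.** If $\delta(u)>\delta_0$, take $U=(1,\dots,1)$ and $C\ge2/\sqrt{\delta_0}$. Otherwise iterate Proposition 4.2. The resulting sequence converges to an exact solution, at distance at most $C_2\sum_{j\ge0}\sqrt{2^{-j}\delta(u)}$ from $u$. ∎

**Remark.** In the orientable case the exponent $1/2$ is optimal, already for $n=2$. Take $u=(e^{sx},e^{sy},1,\dots,1)$ with $x,y\in\mathfrak u$, $[x,y]\ne0$ and $s\to0$. Then $\delta(u)\asymp s^2$ and $w(u)=0$. Every $U$ at distance $o(s)$ from $u$ has $\Phi(U)=1+s^2[x,y]+o(s^2)\ne1$.

## 5. Proof of Theorem C

Constants now depend only on $g$. Write $\delta=\delta(u)$ and $w=w(u)$.

### Upper bounds for $g\ge2$

We cancel the winding number as in [LS]. The $k\times k$ clock and shift matrices, with the other generators equal to $1$, have defect at most $2\pi/k$. For $k\ge3$ their winding number is $\pm1$, according to the order of the two matrices.

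Add to $u$ exactly $|w|$ such tuples of the opposite sign, with $k=\lceil C'/\varepsilon^2\rceil$. The sum has winding number zero and defect at most $\max(\delta,2\pi\varepsilon^2/C')$. If $C'$ and the constant in the hypothesis are large enough, Theorem B gives an exact solution within $\varepsilon$ of this sum. Taking $W$ to be the inclusion of $\mathbb C^n$ proves part (3). Part (1) follows from $|w|\le n\delta/4$.

### The upper bound for $g=1$

Write the pair as $(u,v)$, and assume $\delta=\|uv-vu\|>0$. Divide the circle into $k$ equal arcs of length $\ell\in[\varepsilon/4,\varepsilon/2]$. Put $b=C'\delta/\varepsilon$, with $C'$ an absolute constant chosen below. Taking the constant in the hypothesis large enough ensures $b\le\ell/4$.

By averaging over rotations, we can place the arcs so that at most $2bn/\ell$ eigenvalues of $u$ lie within arc distance $b$ of an endpoint. Enlarge each arc by $b$ on both sides to an open arc $I_j$ with center $z_j$. Let $P_j$ be the spectral projection of $u$ for $I_j$. The space $\mathcal K=\bigoplus_jP_j\mathbb C^n$ satisfies
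$$\dim\mathcal K-n\le2bn/\ell\le8C'n\delta/\varepsilon^2 .$$

Choose a smooth map $f=(f_j):\mathbb T\to\mathbb R^k$ such that $\sum f_j^2=1$, each $f_j$ vanishes off $I_j$, and $|f''|\le C/b^2$ in the Euclidean norm. For example, on each overlap use the cosine and sine of a smooth ramp from $0$ to $\pi/2$. The column $W=f(u)=(f_j(u))_j$ is an isometry into $\mathcal K\subset\mathbb C^k\otimes\mathbb C^n$. We claim that
$$\|(1\otimes v)W-Wv\|\le C\delta/b,\tag{16}$$
with $C$ an absolute constant.

We follow the method of Aleksandrov–Peller [AP]. Write $vuv^*=e^{ia}u$ with $a=a^*$ and $\|a\|\le\pi\delta/2$. The left side of (16) equals $\|f(e^{ia}u)-f(u)\|$.

Let $p$ be a $\mathbb C^k$-valued trigonometric polynomial of degree at most $d$. The function $s\mapsto p(e^{isa}u)$ is entire of exponential type at most $d\|a\|$, and it is bounded by $\|p\|_\infty$ on the real line. Bernstein's inequality, applied to matrix coefficients, gives
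$$\|p(e^{ia}u)-p(u)\|\le d\,\|a\|\,\|p\|_\infty .$$
Jackson's theorem holds for vector-valued functions, since its proof is by convolution. It gives polynomials $p_j$, $j\ge0$, of degree at most $2^j\lceil1/b\rceil$, with $\|f-p_j\|_\infty\le C4^{-j}$. Applying the last inequality to each term of $f=p_0+\sum_j(p_{j+1}-p_j)$ proves (16).

Choose $C'$ so that the bound in (16) is at most $\varepsilon/3$. On $\mathcal K$ put
$$U=\bigoplus_jz_jP_j,\qquad Y=\bigoplus_jP_jvP_j .$$
Functional calculus gives $\|UW-Wu\|\le\ell/2+b\le\varepsilon$. Estimate (16) also holds with $v^*$ in place of $v$. Projecting onto $\mathcal K$, we get
$$\|YW-Wv\|\le\varepsilon/3,\qquad\|Y^*W-Wv^*\|\le\varepsilon/3 .$$
Write $Y=V|Y|$ with $V$ a block diagonal unitary. Then $V$ commutes with $U$. Since $Y$ is a contraction,
$$\|(V-Y)W\|=\|(1-|Y|)W\|\le\|(1-Y^*Y)W\|\le2\varepsilon/3 .$$
Thus $\|VW-Wv\|\le\varepsilon$, which proves part (1) for $g=1$.

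### The lower bound

Let $U\in U(k)^{2g}$ and $W$ be as in the definition of $e(u,\varepsilon)$. Decompose $\mathbb C^k=W\mathbb C^n\oplus(W\mathbb C^n)^\perp$. Both off-diagonal blocks of each $U_i$ have norm at most $\varepsilon$. The lower right block $c_i$ therefore satisfies $\|c_i^*c_i-1\|\le\varepsilon^2$, and it is within $\varepsilon^2$ of its unitary polar part $v_i$.

Expand the lower right block of the identity $\Phi(U)=1$. Every term other than the product of the lower right blocks contains at least two off-diagonal factors. Hence $\delta(v)\le C\varepsilon^2$.

The tuple $u\oplus v$ is within $C\varepsilon$ of $U$. For small $\varepsilon_0$, the two are joined by a path of unitary tuples of defect less than $2$, so $w(u)+w(v)=0$. Therefore
$$|w(u)|=|w(v)|\le(k-n)\,\delta(v)/4\le C\varepsilon^2(k-n).$$
This proves part (2). ∎
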